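\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator*{\avg}{avg}

\title{The Sampling Threshold for Independent Sets in Linear Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor $1+o(1)$ as $k\to\infty$, the largest degree at which independent sets of $k$-uniform linear hypergraphs can be sampled efficiently. There is an explicit constant $c_*\approx1.4674$ such that, for every $\eps>0$ and all large $k$, a perfect sampler runs in expected time $O_\eps(dn^2)$ on all instances with $n$ vertices and maximum degree $d\le(1-\eps)c_*2^k$. For $d>c_*2^k+1$ there is no efficient sampler unless $\mathbf{NP}=\mathbf{RP}$. Earlier algorithms required $d=O(2^k/k^2)$.
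\end{abstract}

\maketitle

\section{Introduction}

An independent set of a hypergraph $\Phi=(V,\CC)$ is a set of vertices that contains no hyperedge. Suppose that $\Phi$ is $k$-uniform, with $n$ vertices and maximum degree $d$. Hermon, Sly and Zhang \cite{HSZ19} proved that the Glauber dynamics on independent sets mixes rapidly when $d\le c\,2^{k/2}$. This is optimal up to the constant \cite{BGGGS19}. Qiu, Wang and Zhang \cite{QWZ22} used coupling from the past to obtain a \emph{perfect} sampler, whose output is exactly uniform, for $d\le c\,2^{k/2}/k$.

For \emph{linear} hypergraphs, in which two hyperedges share at most one vertex, even the order of the threshold has been open. The algorithms of \cite{HSZ19} and \cite{QWZ22} work for $d\le c\,2^k/k^2$, and to our knowledge this is the best previous bound. Uniqueness on the infinite hypertree fails at degrees of order $2^k/k$ \cite{BGGGS19}. Qiu and Wang \cite{QW22} proved hardness for $d\ge5\cdot2^{k-1}+1$. They asked which of these three thresholds, if any, marks the computational transition.

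In this article we locate the transition, including its leading constant. Let $\ell_*=1.2784\ldots$ be the root of $\ell=1+e^{-\ell}$, and put
\[
c_*:=\tfrac14\,\ell_*(1+e^{\ell_*})\approx1.4674 .
\]

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is $k_0$ such that the following holds for all $k\ge k_0$. If $\Phi$ is a $k$-uniform linear hypergraph of maximum degree
\[
d\le(1-\eps)\,c_*\,2^k,
\]
then the Glauber dynamics has spectral gap at least $\eps/(100n)$. Moreover, an exactly uniform independent set of $\Phi$ can be sampled in expected time $O_\eps(dn^2)$.
\end{theorem}

This improves the degree bound of \cite[Theorem 3]{QWZ22} and \cite{HSZ19} by a factor of order $k^2$. It exceeds the hypertree uniqueness threshold by a factor of order $k$. It also yields a fully polynomial randomized approximation scheme (FPRAS) for counting. The constant is optimal, as we show by a sharper analysis of the reduction in \cite{QW22}.

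\begin{theorem}\label{thm:hard}
Let $k\ge3$ and $d>c_*2^k+1$. Unless $\mathbf{NP}=\mathbf{RP}$, there is neither an FPRAS nor a polynomial-time almost uniform sampler for independent sets of $k$-uniform linear hypergraphs of maximum degree at most $d$.
\end{theorem}

A shorter argument gives the right order for every $k$, and it allows hyperedges of different sizes.

\begin{theorem}\label{thm:asym}
Let $\eps\in(0,1)$, and let $\Phi$ be a linear hypergraph of maximum degree $d$ such that
\[
\forall v\in V:\quad\sum_{C\ni v}\min\bigl\{\tfrac12,\,2^{3-|C|}\bigr\}\le1-\eps .
\]
Then the Glauber dynamics has spectral gap at least $\eps/n$, and an exactly uniform independent set can be sampled in expected time $O_\eps(dn^2)$.
\end{theorem}

In particular, $d\le(1-\eps)2^{k-3}$ suffices for every $k$. The asymmetric condition of \cite[Theorem 1]{QWZ22} implies $\sum_{C\ni v}2|C|2^{-|C|}\le1-\eps$. So Theorem~\ref{thm:asym} covers every linear hypergraph that satisfies that condition.

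Our proofs start from a Bochner identity. This method was developed for jump processes in \cite{BCDP06,KKO13}. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJMPPS26} applied it to downward-closed set families, reproving a criterion of \cite{CCCYZ25}; see also \cite{CL26}. Their argument discards a sum of squared second differences and requires a matrix inequality at every configuration. That requirement fails here, because a worst-case configuration can leave behind an arbitrary graph of degree $d$. We keep the second differences. Linearity lets us divide them among the hyperedges, where they compensate for the rare configurations in which a hyperedge is almost full.

Two limitations should be noted. Our running time is quadratic in $n$, while the sampler of \cite{QWZ22} takes time $O(n\log n)$ for fixed $k$ and $d$ in its smaller range. We also leave open the exact threshold for a fixed $k$, and the optimal constant in front of $2^{k/2}$ for hypergraphs that are not linear.

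\subsection*{Relation to the sampling Lov\'asz local lemma}
Consider a constraint system with violation probability $p$ and dependency degree $D$. Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ26} recently gave a near-linear time perfect sampler under the condition $4ep(D+1)^2\le1$. Asymmetric criteria appear in \cite{Ach26,JMP26}. For regular linear hypergraphs we have $p=2^{-k}$ and $D=k(d-1)$, so these results apply when $d=O(2^{k/2}/k)$. Theorem~\ref{thm:main} allows $pD$ to be of order $k$, which is outside the range of the existential local lemma itself.

\section{Preliminaries}

\subsection{Hypergraph independent sets}
Throughout, $\Phi$ is linear and every hyperedge has at least two vertices. Let $\Omega$ be the family of independent sets and $\mu$ the uniform distribution on it. We write $S+v$, $S-v$ and $S\triangle v$ for adding, removing and flipping a vertex. Sums over $u\ne v$ are over ordered pairs, and $\avg$ denotes a uniform average.

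For $f:\Omega\to\mathbb R$, $S\in\Omega$ and distinct $u,w\in S$, put
\[
\partial_uf(S):=f(S)-f(S-u),\qquad \partial_{uw}f(S):=\partial_uf(S)-\partial_uf(S-w).
\]
With $S$ ranging over $\Omega$, define
\[
\cG_u:=\sum_{S\ni u}(\partial_uf(S))^2,\qquad
\cH_u:=\sum_{S\ni u}\sum_{w\in S-u}(\partial_{uw}f(S))^2,\qquad \cE_u:=\cG_u+\cH_u .
\]
Let $\cG$, $\cH$ and $\cE$ be the sums of these quantities over $u$. The \emph{terms} of $\cH$ are indexed by ordered triples $(S,u,w)$.

\subsection{Glauber dynamics and the spectral gap}
Define the generator
\[
Lf(S):=\sum_{v:\,S\triangle v\in\Omega}\bigl(f(S\triangle v)-f(S)\bigr).
\]
The Glauber dynamics has transition matrix $P=I+L/(2n)$. For the counting inner product on $\Omega$,
\[
\langle f,-Lh\rangle=\sum_u\sum_{S\ni u}\partial_uf(S)\,\partial_uh(S).
\]
So $-L$ is symmetric, its eigenvalues lie in $[0,2n]$, and its kernel consists of the constants. If $\|Lf\|^2\ge\gamma\cG$ for all $f$, then every nonzero eigenvalue of $-L$ is at least $\gamma$. In that case $P$ has spectral gap at least $\gamma/(2n)$.

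\section{Perfect Sampler via the Bochner Identity}

\subsection{Defects}
\begin{definition}
A \emph{defect} is a set $U\subseteq V$ that contains exactly one hyperedge, denoted $C_U$.
\end{definition}

Let $U$ be a defect and $u\in C_U$. For nonempty $J\subseteq C_U-u$, the set $U\setminus J$ is independent. Define
\[
G_{U,u}(J):=\partial_uf(U\setminus J),\qquad
H_{U,u}:=\sum_{J\ne\varnothing}\ \sum_{w\in(C_U-u)\setminus J}\bigl(G_{U,u}(J)-G_{U,u}(J+w)\bigr)^2 .
\]
We abbreviate $G(\{v\})$ and $G(\{v,w\})$ to $G(v)$ and $G(vw)$. The \emph{energy} of $U$ is
\[
Q_U:=\sum_{u\ne v\in C_U}G_{U,u}(v)\,G_{U,v}(u).
\]
When $u$ is fixed, a sum over $U$ runs over the defects with $u\in C_U$.

A set $S=U\setminus J$ and the hyperedge $C_U$ determine $U=S\cup C_U$ and $J$. By linearity, two vertices $u,w$ determine the hyperedge. Therefore, for every hyperedge $C\ni u$,
\begin{equation}\label{eq:share}
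\sum_{U:\,C_U=C}\ \sum_JG_{U,u}(J)^2\le\cG_u,\qquad\text{and}\qquad\sum_UH_{U,u}\le\cH_u .
\end{equation}

The next lemma is the Bochner identity of \cite{BCDP06,KKO13,GJMPPS26}, written in terms of defects.

\begin{lemma}\label{lem:bochner}
For every $f$, we have $\|Lf\|^2=2\cG+\cH+\sum_UQ_U$.
\end{lemma}
\begin{proof}
Let $u\in S\in\Omega$. Every flip of a vertex $w\ne u$ that is allowed at $S$ is also allowed at $S-u$. Let $B$ be the set of vertices $v\notin S$ with $S-u+v\in\Omega$ and $S+v\notin\Omega$. Then
\[
-\partial_uLf(S)=2\partial_uf(S)+\sum_{w\ne u:\,S\triangle w\in\Omega}\bigl(\partial_uf(S)-\partial_uf(S\triangle w)\bigr)+\sum_{v\in B}\partial_vf(S-u+v).
\]
Multiply by $\partial_uf(S)$ and sum over $u$ and $S\ni u$. The left side gives $\|Lf\|^2$, and the first two parts on the right give $2\cG$ and $\cH$. For $v\in B$, every hyperedge inside $U=S+v$ contains both $u$ and $v$. By linearity $U$ is a defect. Each defect arises exactly once with each ordered pair in $C_U$, so the last part gives $\sum_UQ_U$.
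\end{proof}

\subsection{The perfect sampler}
We pass from a spectral gap to a perfect sampler by the method of G\"obel, Liu, Manurangsi and Pappik \cite{GLMP24}.

\begin{lemma}\label{lem:sampler}
If $\|Lf\|^2\ge\gamma\cG$ for all $f$, then $\mu$ can be sampled exactly in expected time $O_\gamma(dn^2)$.
\end{lemma}
\begin{proof}
Let $t=\lceil6n^2/\gamma\rceil$, $\delta=4^{-n}$ and $\nu=P^t(\varnothing,\cdot)$. For every $S\in\Omega$,
\[
|\nu(S)-\mu(S)|\le(1-\gamma/(2n))^t\le e^{-3n}\le\delta\mu(S).
\]
Hence $\rho:=(\mu-(1-\delta)\nu)/\delta$ is a probability distribution. The algorithm has two branches.
\begin{itemize}
\item With probability $1-\delta$, run $t$ steps of $P$ from $\varnothing$ and output the result.
\item With probability $\delta$, compute $\rho$ in exact arithmetic and output a sample from it.
\end{itemize}
The output has law $\mu$. In the first branch we store $|C\cap S|$ for each hyperedge $C$, so a step costs $O(d)$. The second branch takes time $2^n\mathrm{poly}(n,t)$ and contributes $O_\gamma(1)$ to the expectation.
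\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:asym}}
By Lemma~\ref{lem:sampler}, it suffices to prove $\|Lf\|^2\ge\gamma\cG$. Lemma~\ref{lem:asym} does this with $\gamma=2\eps$ for Theorem~\ref{thm:asym}. Lemma~\ref{lem:sharp} does it with $\gamma=\eps/50$ for Theorem~\ref{thm:main}.

The FPRAS follows by the usual reduction \cite{JVV86}, adding one hyperedge at a time. Each intermediate hypergraph satisfies the same hypothesis, and each addition retains at least $3/4$ of the independent sets.

\section{The Energy of Defects}

Put $m:=|C_U|-1$. The function $G_{U,u}$ lives on the nonempty subsets of an $m$-element set. The sets of size $j$ form \emph{level} $j$. There are $e_j:=m\binom{m-1}{j}$ cube edges between levels $j$ and $j+1$.

\subsection{Hyperedges of arbitrary sizes}

\begin{lemma}\label{lem:asym}
Under the hypothesis of Theorem~\ref{thm:asym}, $\|Lf\|^2\ge2\eps\cG$ for all $f$.
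\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bochner} and \eqref{eq:share}, it is enough to show that every defect satisfies
\begin{equation}\label{eq:local}
Q_U+\sum_uH_{U,u}\ge-\min\{1,2^{3-m}\}\sum_u\sum_JG_{U,u}(J)^2 .
\end{equation}
For $m\le3$ this follows from $Q_U\ge-\sum_{u\ne v}G_{U,u}(v)^2$.

Let $m\ge4$. Write $G_{U,u}(v)=b_u+h_{uv}$, where $b_u$ is the mean of $G_{U,u}$ on level one. We have $\sum_{u\ne v}b_ub_v\ge-\sum_ub_u^2$ and $2b_vh_{uv}\ge-\frac2{m-2}b_v^2-\frac{m-2}2h_{uv}^2$. Thus
\[
Q_U\ge-\frac{3m-2}{m-2}\sum_ub_u^2-\frac m2\sum_{u\ne v}h_{uv}^2 .
\]

Fix $u$ and write $G=G_{U,u}=\bar G+\tilde G$, where $\bar G$ equals the mean $\bar G_j$ on level $j$. The quadratic form $H=H_{U,u}$ is invariant under permutations, so $H(G)=H(\bar G)+H(\tilde G)$. Comparing $\tilde G(v)$ with $\tilde G(w)$ through $\tilde G(vw)$ gives
\[
\sum_vh_{uv}^2=\frac1m\sum_{\{v,w\}}\bigl(\tilde G(v)-\tilde G(w)\bigr)^2\le\frac2mH(\tilde G).
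\]
Let $T_j$ be the fraction of nonempty sets that have size greater than $j$. Then $b_u=\avg_JG(J)+\sum_{j=1}^{m-1}T_j(\bar G_j-\bar G_{j+1})$. By Cauchy--Schwarz,
\[
b_u^2\le\Bigl(\frac{2^m}{8(2^m-1)}+\rho_m\Bigr)\Bigl(2^{3-m}\sum_JG(J)^2+H(\bar G)\Bigr),\qquad\rho_m:=\sum_{j=1}^{m-1}\frac{T_j^2}{e_j}.
\]
It remains to check that $\frac2{15}+\rho_m\le\frac{m-2}{3m-2}$. For $m=4,5,6,7$, direct evaluation gives $\rho_m<0.056,\ 0.047,\ 0.038,\ 0.030$ respectively, and the right side is at least $\frac15$. For $m\ge8$, each summand of $\rho_m$ is at most $\frac1{m(m-1)}$. So $\rho_m\le\frac18$, while the right side is at least $\frac3{11}$. This proves \eqref{eq:local}.
\end{proof}

\subsection{Refined analysis for uniform hypergraphs}

\begin{lemma}\label{lem:sharp}
Under the hypothesis of Theorem~\ref{thm:main}, $\|Lf\|^2\ge\frac\eps{50}\cG$ for all $f$.
\end{lemma}

The rest of this section proves Lemma~\ref{lem:sharp}. Asymptotic notation refers to $k\to\infty$ with $\eps$ fixed, and it is uniform in $\Phi$ and $f$. Note that $d=O(2^m)$. We set
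\[
m=k-1,\qquad\kappa=\binom m2,\qquad K=\lfloor\sqrt k\rfloor,\qquad\theta=\eps/10 .
\]
For $\ell\ge0$ define
\[
y(\ell):=\frac2{1+e^\ell},\qquad s(\ell):=\frac\ell{1+e^{-\ell}},\qquad r(\ell):=\int_0^1e^{-t\min\{\ell,4\}}\,dt .
\]
Put $y_*:=y(\ell_*)\approx0.4356$ and $q:=e^{-\ell_*}=\ell_*-1\approx0.2785$. The function $s$ is increasing, $s(\ell_*)=1$, and $2c_*y_*=\ell_*$.

We first split the energy into two main terms. We then assign a \emph{load} to each vertex of a defect and bound both terms through the loads. Lemma~\ref{lem:block} treats the second term. Lemmas~\ref{lem:weights} and~\ref{lem:spread} treat the first.

\subsection*{Splitting the energy}
Let $a_{U,u}$ be the mean of $G_{U,u}$ on level two.

\begin{lemma}\label{lem:cube}
With $G=G_{U,u}$, $H=H_{U,u}$ and $a=a_{U,u}$,
\[
\avg_{|J|=2}(G(J)-a)^2=O(k^{-3})H,\qquad2^{-m}\sum_J(G(J)-a)^2=O(k^{-1})H .
\]
Consequently,
\begin{equation}\label{eq:bulk}
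a^2\le\avg_{|J|=2}G(J)^2=O\Bigl(2^{-m}\sum_JG(J)^2+H/k\Bigr),\qquad\sum_Ua_{U,u}^2=O(\cE_u).
\end{equation}
\end{lemma}
\begin{proof}
Take independent uniform sets $J,J'$ of size two. Join them by a uniformly random shortest path within levels two and three. The path has at most four steps, and by symmetry each step is uniform among the $e_2$ available edges. So $\mathbf E(G(J)-G(J'))^2\le16H/e_2$, which gives the first bound.

Next take a uniformly random maximal chain $J_1\subset\dots\subset J_m$. For every $j$, Cauchy--Schwarz gives $\mathbf E(G(J_j)-G(J_2))^2\le H\sum_{i=1}^{m-1}e_i^{-1}\le2H/m$. This gives the second bound. Then \eqref{eq:bulk} follows from these two bounds and \eqref{eq:share}.
\end{proof}

For $S\in\Omega$ and a hyperedge $C$ with $C\setminus S=\{v\}$, define
\[
\beta(S,C):=\sum_{u\in C-v}\ \avg_{w\in C-u-v}\partial_{uw}f(S).
\]

\begin{lemma}\label{lem:split}
We have
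\[
\sum_UQ_U\ge\sum_U\Bigl(\sum_{u\ne v}a_{U,u}a_{U,v}+2\sum_va_{U,v}\,\beta(U-v,C_U)\Bigr)-o(1)\cE .
\]
\end{lemma}
\begin{proof}
Fix $U$ and drop it from the subscripts. Write $G_u(v)=a_u+h_{uv}$ and $h_{uv}=h'_{uv}+h''_{uv}$, where
\[
h'_{uv}=G_u(v)-\avg_wG_u(vw),\qquad h''_{uv}=\avg_wG_u(vw)-a_u .
\]
Jensen's inequality and Lemma~\ref{lem:cube} give $\sum_v(h'_{uv})^2=O(k^{-1})H_u$ and $\sum_v(h''_{uv})^2=O(k^{-2})H_u$. Also $\sum_uh'_{uv}=\beta(U-v,C_U)$. So $Q_U$ equals the bracket in the statement plus
\[
2\sum_{u\ne v}a_vh''_{uv}+\sum_{u\ne v}h_{uv}h_{vu}.
\]
In absolute value this is at most
\[
k^{-1/2}\sum_va_v^2+k^{3/2}\sum_{u\ne v}(h''_{uv})^2+\sum_{u\ne v}h_{uv}^2=O(k^{-1/2})\sum_u(a_u^2+H_u).
\]
Sum over $U$, using \eqref{eq:share} and \eqref{eq:bulk}.
\end{proof}

\subsection*{Loads and good defects}
For $v\in X\subseteq V$, let $\cN_v(X)$ be the set of hyperedges $C'\ni v$ with two properties: $|C'\setminus X|=2$, and $C'$ is the only hyperedge that lies in $X\cup C'$ but not in $X$. The \emph{load} of $v$ at an independent set $S\ni v$, and at a defect $U$ with $v\in C_U$, is defined by
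\[
\ell_v(S):=\frac{|\cN_v(S)|}\kappa,\qquad\ell_{U,v}:=\frac{|\cN_v(U)|+1}\kappa .
\]

\begin{definition}
A hyperedge is \emph{near} a set if at most $2K+3$ of its vertices lie outside that set. A \emph{tangle} for $(C,X)$ is a sequence of distinct hyperedges $C_0=C,C_1,\dots,C_j$ with $j\le3$, all near $X\cup C$, such that each $C_i$ with $i\ge1$ meets the union of its predecessors, and $C_j$ meets that union in at least two vertices. A defect $U$ is \emph{bad} if $(C_U,U)$ has a tangle, and \emph{good} otherwise.
\end{definition}

For a family $Y$ of hyperedges, write $U_Y:=U\cup\bigcup_{C'\in Y}C'$.

\begin{lemma}\label{lem:good}
Let $U$ be good, $C=C_U$ and $u\in C$.
\begin{enumerate}
\item[(a)] Let $Y\subseteq\bigcup_{v\in C}\cN_v(U)$ with $|Y|\le K+1$. The sets $C'\setminus C$ for $C'\in Y$ are pairwise disjoint. The hyperedges inside $U_Y$ are exactly $C$ and the members of $Y$.
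\item[(b)] Let $\varnothing\ne J\subseteq C-u$ and $Y\subseteq\bigcup_{v\in J}\cN_v(U)$ with $|Y|\le K$. Then $U_Y\setminus J\in\Omega$ and $\cN_u(U)\subseteq\cN_u(U_Y\setminus J)$.
\item[(c)] If $J\subseteq C-u$ and $|J|=2$, then $\ell_u(U\setminus J)=\ell_{U,u}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If distinct $C',C''\in Y$ meet outside $C$, then $(C,C',C'')$ is a tangle. Suppose that another hyperedge $C^*$ lies in $U_Y$. It is near $U$. By the definition of $\cN_v(U)$, it does not lie in $U\cup C'$ for any single $C'\in Y$. So it meets both $C'\setminus U$ and $C''\setminus U$ for some distinct $C',C''\in Y$. Then $(C,C',C'',C^*)$ is a tangle.

(b) The set $J$ meets $C$ and every member of $Y$, so independence follows from (a). A hyperedge $C''\in\cN_u(U)$ avoids $J$ by linearity. Applying (a) to $Y+C''$ shows that $C''\in\cN_u(U_Y\setminus J)$.

(c) By (b), $\cN_u(U\setminus J)$ contains $\cN_u(U)$, and it clearly contains $C$. Suppose that it contains some further $C'$. Then $|C'\setminus U|=2$, and $U\cup C'$ contains a hyperedge $C^*\ne C,C'$. This hyperedge must meet both $C'\setminus U$ and $J$. So $(C,C',C^*)$ is a tangle.
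\end{proof}

Bad defects are rare, but $f$ might concentrate on them. The next lemma shows that $\cH$ pays for any such concentration. Its proof is a standard Lyapunov function argument.

\begin{lemma}\label{lem:bad}
For every $u$, we have $\sum_{U\text{ bad}}\avg_{|J|=2}G_{U,u}(J)^2=O(1/k)\,\cE_u$.
\end{lemma}
\begin{proof}
For $u\in X\subseteq V$, let $W(X)\in[0,1]$ be $1/d$ times the number of hyperedges $C\ni u$ such that $(C,X)$ has a tangle. The function $W$ is increasing. Write $g=\partial_uf$. By \eqref{eq:bulk} and \eqref{eq:share}, it suffices to prove
\begin{equation}\label{eq:hardy}
\frac k2\sum_{S\ni u}W(S)g(S)^2\le\cG_u+\cH_u .
\end{equation}

Let $X$ be uniform among all subsets of $V$ that contain $u$. Given $C$, there are at most $(3kd)^{j-1}(3k)^2$ candidate tangles of length $j$, because the last hyperedge is determined by two of its vertices. Each $C_i$ with $i\ge1$ has at least $k-3$ vertices outside its predecessors. Hence a candidate is near $X\cup C$ with probability at most $2^{-jk+o(k)}$. It follows that $\mathbf EW\le2^{-k+o(k)}\le e^{-k/2}$.

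Let $L_0$ be the generator that flips each vertex of $V-u$ at rate one, with no constraints. Let $\Lambda$ be the top eigenvalue of $L_0+\frac k2W$, with eigenfunction $\phi>0$. The logarithmic Sobolev inequality on the cube \cite{Gro75} states that $\mathrm{Ent}(h^2)\le\mathbf E[-hL_0h]$. If $\mathbf Eh^2=1$, the entropy inequality gives $\mathbf E[\frac k2Wh^2]\le\mathrm{Ent}(h^2)+\log\mathbf Ee^{kW/2}$. Therefore
\[
\Lambda\le\log\mathbf Ee^{kW/2}\le\log(1+e^{k/2}\mathbf EW)\le1 .
\]
Both $e^{tL_0}$ and multiplication by $e^{tkW/2}$ preserve nonnegative increasing functions. By the Trotter formula, so does $e^{t(L_0+kW/2)}$. Applying it to the constant function and letting $t\to\infty$ shows that $\phi$ is increasing.

Let $L_u$ be the restriction of these flips to $\{S\in\Omega:u\in S\}$. It omits only insertions, so $L_u\phi\le L_0\phi\le(1-\frac k2W)\phi$. Summing over unordered adjacent pairs $S,S'$ in this space,
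\[
\sum_Sg(S)^2\,\frac{-L_u\phi(S)}{\phi(S)}=\sum_{S\sim S'}\bigl(\phi(S)-\phi(S')\bigr)\Bigl(\frac{g(S)^2}{\phi(S)}-\frac{g(S')^2}{\phi(S')}\Bigr)\le\sum_{S\sim S'}\bigl(g(S)-g(S')\bigr)^2=\cH_u .
\]
This proves \eqref{eq:hardy}.
\end{proof}

\subsection*{The second term}
Cauchy--Schwarz bounds $\beta(U-v,C_U)^2$ by second differences inside $C_U$. We gain a further factor $r(\ell_{U,v})$ by also using configurations in which other hyperedges through $v$ are almost full.

\begin{lemma}\label{lem:block}
Put $r_{U,v}:=r(\ell_{U,v})$ if $U$ is good, and $r_{U,v}:=1$ if $U$ is bad. Then
\[
\sum_U\sum_{v\in C_U}\frac{\beta(U-v,C_U)^2}{r_{U,v}}\le(1+o(1))\cH .
\]
\end{lemma}
\begin{proof}
\emph{A single defect.} Let $U$ be good and $v\in C=C_U$. Choose $\cN\subseteq\cN_v(U)$ of size $N=\min\{|\cN_v(U)|,4\kappa\}$. For $Y\subseteq\cN$ with $|Y|\le K$, put $b(Y):=\beta(U_Y-v,C)$. This is defined by Lemma~\ref{lem:good}(a).

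Consider the chain on these sets $Y$ that deletes each element at rate $1$ and inserts each element at rate $1/\kappa$, subject to $|Y|\le K$. Its generator $M$ is reversible for the weights $\kappa^{-|Y|}$. The quadratic form of $I-M$ is
\[
E(b)=\sum_Y\kappa^{-|Y|}\Bigl(b(Y)^2+\sum_{C'\in Y}\bigl(b(Y)-b(Y-C')\bigr)^2\Bigr).
\]
Cauchy--Schwarz for this form gives
\[
b(\varnothing)^2\le(I-M)^{-1}(\varnothing,\varnothing)\,E(b)=E(b)\int_0^\infty e^{-t}\,\mathbf{Pr}_\varnothing[Y_t=\varnothing]\,dt .
\]
Without the size restriction, the elements evolve independently. Each is present at time $t$ with probability at least $(1-e^{-t})/(1+\kappa)$. The integral would then be at most
\[
\int_0^\infty e^{-t}\exp\Bigl(-\frac{N(1-e^{-t})}{1+\kappa}\Bigr)dt=r\Bigl(\frac N{1+\kappa}\Bigr)=r(\ell_{U,v})+o(1).
\]
The restriction matters only if more than $K$ insertions are attempted before an independent exponential time of mean one. The total insertion rate is at most $4$, so this has probability at most $(4/5)^K$. Since $r\ge r(4)>0$, we obtain
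\begin{equation}\label{eq:green}
\beta(U-v,C)^2/r_{U,v}\le(1+o(1))E(b).
\end{equation}

\emph{Summing over defects.} The set $S=U_Y-v$ and the hyperedge $C$ determine $v$. They also determine $Y$, by Lemma~\ref{lem:good}(a). The defect $U$ is obtained from $S+v$ by deleting two vertices of $C'-v$ for each $C'\in Y$. This leaves at most $\kappa^{|Y|}$ choices, each of weight $\kappa^{-|Y|}$. For bad $U$ we use only $Y=\varnothing$.

Call $(S,C,C')$ \emph{used} if it arises in this way from a good defect, with $C'\in Y$. By \eqref{eq:green}, the sum in the lemma is at most $1+o(1)$ times
\begin{equation}\label{eq:two}
\sum_{(S,C):\,|C\setminus S|=1}\beta(S,C)^2+\sum_{(S,C,C')\text{ used}}\ \avg_{x\ne z\in C'-v}\bigl(\beta(S,C)-\beta(S-x-z,C)\bigr)^2 .
\end{equation}

We bound each summand by terms of $\cH$. In the first sum,
\[
\beta(S,C)^2\le\frac m{m-1}\sum_{u\ne w\in C-v}(\partial_{uw}f(S))^2 .
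\]
In the second sum, the difference equals
\[
\sum_{u\in C-v}\ \avg_{w\in C-u-v}\bigl[\partial_{ux}f(S)+\partial_{uz}f(S-x)-\partial_{ux}f(S-w)-\partial_{uz}f(S-w-x)\bigr].
\]
Apply Cauchy--Schwarz over $u$, Jensen's inequality over $w$, and the inequality
\[
(t_1+t_2+t_3+t_4)^2\le(1+k^{-1/2})t_1^2+3(1+k^{1/2})(t_2^2+t_3^2+t_4^2).
\]
After averaging over $x$ and $z$, the summand is bounded by a combination of the terms $(S\setminus Z,u,x)$ of $\cH$, where $u\in C-v$, $x\in C'-v$, $Z\subseteq(C\cup C')-v$ and $|Z|\le2$. The coefficient is $1+k^{-1/2}$ when $Z=\varnothing$, and $O(k^{-1/2})$ otherwise.

\emph{No term is charged twice.} By linearity, two summands of the first sum never charge the same term. Suppose that a term $(S',u,x)$ is charged by a used triple $(S,C,C')$ coming from the good defect $U$. Then $|S'\setminus U|\le2K$. So every hyperedge with at most three vertices outside $S'$ is near $U$.

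If a summand $(S',D)$ of the first sum also charges this term, then $u,x\in D$, and $(C,C',D)$ is a tangle. Suppose instead that a used triple $(\tilde S,D,D')$ charges it. Then $u\in D$ and $x\in D'$, both hyperedges are near $U$, and they share a vertex $\tilde v\notin S'$. Note that $D\ne C'$ and $D'\ne C$. If $(D,D')\ne(C,C')$, append to $(C,C')$ those of $D,D'$ that are new. The last one appended meets its predecessors in $\tilde v$ and in one of $u,x$. This is a tangle. Hence $(D,D')=(C,C')$, and then $\tilde S=(S'\cup C\cup C')-v=S$.

Thus \eqref{eq:two} is at most $(1+o(1))\cH$.
\end{proof}

\subsection*{The first term}
The bound $\sum_{u\ne v}a_ua_v\ge-\sum_ua_u^2$ treats all vertices equally. We shift its cost from heavily loaded vertices to lightly loaded ones. The weights play the role of the potential functions used for two-spin systems \cite{LLY13}.

Let $\mathcal I\subset(0,\ell_*)$ be the interval on which $\frac1{1+2\theta}<s(\ell)<\frac1{1+\theta}$. Let $\chi(\ell)$ be the fraction of $\mathcal I$ that lies below $\ell$. The function $\chi$ is nondecreasing and $O(1)$-Lipschitz, and $\chi(\ell)=1$ for $\ell\ge\ell_*$.

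\begin{lemma}\label{lem:weights}
Given positive numbers $(\ell_v)_{v\in C}$, put $\pi_u:=\prod_{v\in C-u}y(\ell_v)$ and
\[
\alpha_u:=\frac{1-\chi(\ell_u)}{(1+\theta)s(\ell_u)}+\chi(\ell_u)(1+2\theta)\Bigl(\frac{\ell_*y_*}{\max\{\pi_u,y_*\}}-q\Bigr).
\]
Then $\sum_{u\ne v}a_ua_v\ge-\sum_u\alpha_ua_u^2$ for all real $(a_u)_{u\in C}$.
\end{lemma}
\begin{proof}
We need two calculus facts. Write $p=1/(1+e^\ell)$, so that $y=2p$ and $s=\ell(1-p)$.

First, let $t(\ell)=-\log y(\ell)$. Then $ds/dt=1+\ell p$ and $(\ell p)'=p(1-s)$. So for $0\le\ell\le\ell_*$, the quantity $s$ is a convex increasing function of $t$ that vanishes at $t=0$.

Second, the derivative of $y(\ell)(s(\ell)+q)$ is $2p(1-p)\bigl(1-q-\ell\tanh(\ell/2)\bigr)$. It is nonnegative on $[0,\ell_*]$, because $\ell_*\tanh(\ell_*/2)=1-q$. Since $1+q=\ell_*$, it follows that
\begin{equation}\label{eq:tangent}
\min\{1,s(\lambda)\}\le\frac{\ell_*y_*}{\max\{y(\lambda),y_*\}}-q\qquad\text{for all }\lambda\ge0 .
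\end{equation}

Now fix $\ell^\circ\in\mathcal I$, and replace $\chi(\ell)$ by the indicator of $\ell>\ell^\circ$. It suffices to treat this case, since averaging over $\ell^\circ$ recovers the lemma. Call $v$ \emph{light} if $\ell_v\le\ell^\circ$. A light vertex has $\alpha_v=1/\sigma(\ell_v)>1$, where $\sigma:=(1+\theta)s$.

If every $\alpha_v$ is at least $1$, we are done. Otherwise some vertex $u$ that is not light has $\alpha_u<1$. Define $\lambda$ by $y(\lambda)=\pi_u$, that is, $t(\lambda)=\sum_{v\ne u}t(\ell_v)$. By \eqref{eq:tangent}, $(1+2\theta)s(\lambda)\le\alpha_u<1$. Hence $\ell_v\le\lambda<\ell^\circ$ for all $v\ne u$, and all these vertices are light.

On $[0,t(\lambda)]$, the function $\sigma/(1-\sigma)$ is convex in $t$ and vanishes at $0$. It is therefore superadditive, and
\[
1+\sum_{v\ne u}\frac1{\alpha_v-1}=1+\sum_{v\ne u}\frac{\sigma(\ell_v)}{1-\sigma(\ell_v)}\le\frac1{1-\sigma(\lambda)}\le\frac1{1-\alpha_u}.
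\]
Apply Cauchy--Schwarz to $a_u=\sum_va_v-\sum_{v\ne u}a_v$. This gives
\[
(1-\alpha_u)a_u^2\le\Bigl(\sum_va_v\Bigr)^2+\sum_{v\ne u}(\alpha_v-1)a_v^2,
\]
which is the claim.
\end{proof}

For a good defect $U$, put $\pi_{U,u}:=\prod_{v\in C_U-u}y(\ell_{U,v})$. The factor $1/\pi_{U,u}$ in the weights can be afforded because $U$ accounts for about $2^m/\pi_{U,u}$ independent sets. The next lemma makes this precise. It is where the exact degree bound enters.

\begin{lemma}\label{lem:spread}
For every $u$, with $g=\partial_uf$,
\[
\sum_{U\text{ good}}\frac{\chi(\ell_{U,u})\,a_{U,u}^2}{\max\{\pi_{U,u},y_*\}}\le\frac d{2^m}\sum_{S\ni u}\chi(\ell_u(S))\,g(S)^2+o(1)\cE_u .
\]
\end{lemma}
\begin{proof}
Fix a good $U$, and write $C=C_U$ and $a=a_{U,u}$. For $v\in C-u$ choose $\cN'_v\subseteq\cN_v(U)$, of size $N_v$, so that
\[
\sum_vN_v=\min\Bigl\{\sum_v|\cN_v(U)|,\,4\kappa\Bigr\}.
\]
Consider the pairs $(J,Y)$ with $\varnothing\ne J\subseteq C-u$, $Y\subseteq\bigcup_{v\in J}\cN'_v$ and $|Y|\le K$. Give such a pair the weight $\omega=\kappa^{-|Y|}$, and put $S_{J,Y}:=U_Y\setminus J\in\Omega$. For each $J$, the weights sum to at most $e^4$.

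\emph{The total weight.} Without the restrictions $J\ne\varnothing$ and $|Y|\le K$, the total weight would be
\[
\prod_v\bigl(1+(1+1/\kappa)^{N_v}\bigr)\ge(1-o(1))\,2^m\prod_vy(N_v/\kappa)^{-1}.
\]
The restrictions remove at most $1+2^m\sum_{i>K}4^i/i!=o(2^m)$. Suppose that $\cN'_v=\cN_v(U)$ for all $v$. Since $\log y$ is $1$-Lipschitz, the last product is then at least $e^{-m/\kappa}/\pi_{U,u}$. Otherwise $\sum_vN_v=4\kappa$. Since $1/y(\ell)\ge e^{\ell/2}$, the product is then at least $e^2>1/y_*$. In both cases,
\[
\sum\omega\ge(1-o(1))\,\frac{2^m}{\max\{\pi_{U,u},y_*\}} .
\]

\emph{Comparing $a$ with $g$.} For each pair,
\[
a^2\le(1+k^{-1/4})\,g(S_{J,Y})^2+O(k^{1/4})\Bigl[\bigl(G_{U,u}(J)-a\bigr)^2+\bigl(g(S_{J,Y})-g(S_{J,\varnothing})\bigr)^2\Bigr].
\]
Multiply by $2^{-m}\omega\,\chi(\ell_{U,u})$, and sum over $(J,Y)$ and $U$. We bound the three resulting sums in turn.

The set $S=S_{J,Y}$ and the hyperedge $C$ determine $J$ and $Y$, by Lemma~\ref{lem:good}(a). They leave at most $\kappa^{|Y|}$ choices for $U$. So each pair $(S,C)$ receives total weight at most one. Lemma~\ref{lem:good}(b) gives $\chi(\ell_{U,u})\le\chi(\ell_u(S))+o(1)$. As there are at most $d$ choices of $C$, the first sum is at most the main term of the lemma plus $o(1)\cG_u$.

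By Lemma~\ref{lem:cube} and \eqref{eq:share}, the second sum is $O(k^{-3/4})\cH_u$.

For the third sum, add the members of $Y$ one at a time. A step ending at $Y'$ can occur only for sets $Y\supseteq Y'$, whose total weight is at most $e^4\kappa^{-|Y'|}$. Cauchy--Schwarz therefore gives
\[
\sum_{J,Y}\omega\,\bigl(g(S_{J,Y})-g(S_{J,\varnothing})\bigr)^2\le Ke^4\sum_{J,Y}\omega\sum_{C'\in Y}\bigl(g(S_{J,Y})-g(S_{J,Y-C'})\bigr)^2 .
\]
Here $C'\setminus S_{J,Y}$ is a single vertex $v$, and $u$ and $v$ determine $C$. Counting the choices of $U$ as above, the sum of the right side over all good $U$ is at most
\[
2Ke^4\sum_{S\ni u}\ \sum_{C'\not\ni u:\,|C'\setminus S|=1}\ \avg_{x\ne z\in C'\cap S}\Bigl[(\partial_{ux}f(S))^2+(\partial_{uz}f(S-x))^2\Bigr].
\]
A given term of $\cH_u$ occurs in the first position for at most $d$ hyperedges $C'$, each time with coefficient $1/m$. It occurs in the second position for at most $2d$ pairs $(C',x)$, each time with coefficient $1/(m(m-1))$. So the display is $O(Kd/k)\cH_u$. After multiplication by $O(k^{1/4})2^{-m}$, the third sum is $O(k^{-1/4})\cH_u$.
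\end{proof}

\subsection*{Completing the proof of Lemma~\ref{lem:sharp}}
Start from Lemma~\ref{lem:split}, and use
\[
2a_{U,v}\,\beta\ge-(1+\theta)r_{U,v}\,a_{U,v}^2-\frac{\beta^2}{(1+\theta)r_{U,v}} .
\]
Lemma~\ref{lem:block} bounds the sum of the $\beta^2$ terms. For good $U$, apply Lemma~\ref{lem:weights} to the loads $\ell_{U,v}$. For bad $U$, use $\sum_{u\ne v}a_ua_v\ge-\sum_ua_u^2$ and Lemma~\ref{lem:bad}. We obtain
\begin{equation}\label{eq:almost}
\sum_UQ_U\ge-\frac{\cH}{1+\theta}-o(1)\cE-\sum_u\sum_{U\text{ good}}\Bigl(\varphi(\ell_{U,u})+\frac{(1+2\theta)\ell_*y_*\,\chi(\ell_{U,u})}{\max\{\pi_{U,u},y_*\}}\Bigr)a_{U,u}^2,
\end{equation}
where
\[
\varphi(\ell):=\frac{1-\chi(\ell)}{(1+\theta)s(\ell)}-(1+2\theta)q\,\chi(\ell)+(1+\theta)r(\ell)\ge-1 .
\]

Fix $u$ and write $g=\partial_uf$. Since $\varphi\ge-1$, Lemma~\ref{lem:cube} and Lemma~\ref{lem:good}(c) show that every good $U$ satisfies
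\[
\varphi(\ell_{U,u})\,a_{U,u}^2\le\frac1\kappa\sum_{|J|=2}\varphi(\ell_u(U\setminus J))\,g(U\setminus J)^2+O(k^{-3})H_{U,u}.
\]
The pairs $(U,J)$ with $|J|=2$ correspond bijectively to the pairs $(S,C)$ with $C\in\cN_u(S)$. By Lemma~\ref{lem:bad} and $\varphi\ge-1$, including the bad defects in this count costs only $o(1)\cE_u$. Therefore
\[
\sum_{U\text{ good}}\varphi(\ell_{U,u})\,a_{U,u}^2\le\sum_{S\ni u}\ell_u(S)\,\varphi(\ell_u(S))\,g(S)^2+o(1)\cE_u,
\]
where sets with $\ell_u(S)=0$ contribute nothing.

Add Lemma~\ref{lem:spread}, noting that $\ell_*y_*d/2^m\le(1-\eps)\ell_*^2$. The inner sum in \eqref{eq:almost} is then at most $\sum_{S\ni u}\Psi(\ell_u(S))g(S)^2+o(1)\cE_u$, where $\Psi=(1-\chi)\Psi_0+\chi\Psi_1$ and
\[
\Psi_0(\ell)=\frac{1+e^{-\ell}}{1+\theta}+(1+\theta)\ell r(\ell),\qquad
\Psi_1(\ell)=(1+2\theta)\bigl((1-\eps)\ell_*^2-q\ell\bigr)+(1+\theta)\ell r(\ell).
\]
For $\ell\le4$ we have $\ell r(\ell)=1-e^{-\ell}$.

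The function $\Psi_0$ matters only for $\ell\le\ell_*$, where $e^{-\ell}\ge q>\frac14$. There
\[
\Psi_0(\ell)=2+\frac{\theta^2-e^{-\ell}(2\theta+\theta^2)}{1+\theta}\le2-\frac\theta4 .
\]
The line $\ell_*^2-q\ell$ is tangent at $\ell_*$ to the convex function $1+e^{-\ell}$. So $\ell_*^2-q\ell+\ell r(\ell)\le2$ for $\ell\le4$. The same holds for $\ell>4$, because $r(4)<\frac14<q$. Hence
\[
\Psi_1(\ell)\le(1+2\theta)(2-\eps\ell_*^2)\le2-\eps .
\]

Thus $\Psi\le2-\theta/4$ everywhere. Lemma~\ref{lem:bochner} and \eqref{eq:almost} now give
\[
\|Lf\|^2\ge\Bigl(\frac\theta4-o(1)\Bigr)\cG+\Bigl(\frac\theta{1+\theta}-o(1)\Bigr)\cH\ge\frac\eps{50}\,\cG
\]
for all sufficiently large $k$.\qed

\section{Hardness above the Threshold}

We use the following case of a theorem of Sly and Sun \cite{SS14}. Let $d\ge3$ and $0<\eta<1$. For a graph $\Gamma$, put $Z(\Gamma)=\sum_{A\subseteq V(\Gamma)}(1-\eta)^{e(A)}$, where $e(A)$ counts the edges inside $A$. Let $\hat x$ be the unique positive fixed point of
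\[
F(x)=\Bigl(1-\frac{\eta x}{1+x}\Bigr)^{d-1}.
\]
If $|F'(\hat x)|>1$, which is the condition for non-uniqueness on the $d$-regular tree, then $Z$ has no FPRAS on $d$-regular graphs unless $\mathbf{NP}=\mathbf{RP}$.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
As in \cite{QW22}, take a $d$-regular graph $\Gamma$ and add $k-2$ private vertices to each edge. The result is a $k$-uniform linear hypergraph of maximum degree $d$. It has $2^{(k-2)|E(\Gamma)|}Z(\Gamma)$ independent sets, where $\eta=2^{2-k}$.

Write $\hat x=e^{-\ell}$ and $p=1/(1+e^\ell)$. The fixed point equation reads $\ell=-(d-1)\log(1-\eta p)$, so
\[
(d-1)\eta p\le\ell\le\frac{(d-1)\eta p}{1-\eta p}.
\]
The left inequality gives $\ell(1+e^\ell)\ge(d-1)\eta>4c_*$, and hence $\ell>\ell_*$. The right inequality then gives
\[
|F'(\hat x)|=\frac{(d-1)\eta p(1-p)}{1-\eta p}\ge\ell(1-p)=s(\ell)>1 .
\]
So there is no FPRAS unless $\mathbf{NP}=\mathbf{RP}$. A polynomial-time almost uniform sampler would give one, by adding hyperedges one at a time.
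\end{proof}

\end{document}
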